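\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\dd}{{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step~#1.}}

\title{Strongly coupled monopoles do not bind}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Yang--Mills--Higgs energy; magnetic monopole; hedgehog; ball construction}
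\subjclass[2020]{58E15, 81T13, 49J10}

\begin{document}

\begin{abstract}
We prove that for every sufficiently large Higgs coupling, every $SU(2)$ Yang--Mills--Higgs configuration on $\R^3$ of magnetic charge $N$, $|N|\geq2$, has energy strictly greater than $|N|$ times the least energy in charge one. This bound is the exact infimum, so there is no energy minimiser in any such charge. The threshold for the coupling is independent of $N$. This confirms, at strong coupling, the expectation that like monopoles do not bind, which was tested numerically in [B. Kleihaus, J. Kunz and D. H. Tchrakian, Interaction energy of 't Hooft--Polyakov monopoles, arXiv:hep-th/9804192].
\end{abstract}
\maketitle

\section{Introduction}

Identify $\mathfrak{su}(2)$ with $(\R^3,\times)$. A \emph{configuration} $u=(A,\Phi)$ consists of smooth maps $A_1,A_2,A_3,\Phi:\R^3\to\R^3$. Put $D_i=\p_i+A_i\times$, $F_{ij}=\p_iA_j-\p_jA_i+A_i\times A_j$ and $H_i=-\frac12\epsilon_{ijk}F_{jk}$. The Yang--Mills--Higgs energy with coupling $\lambda>0$ is
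\begin{equation*}
\E_\lambda[u]:=\int_{\R^3}e\,\dd x,\qquad e:=\frac12|H|^2+\frac12|D\Phi|^2+V,\qquad V:=\frac\lambda8\big(1-|\Phi|^2\big)^2.
\end{equation*}
If it is finite, the \emph{charge} $\frac1{4\pi}\int q\,\dd x$, where $q:=H_i\cdot D_i\Phi$, is an integer \cite{JT,Groisser}. Set
\begin{equation*}
\mathscr{A}_N:=\Big\{u:\ \E_\lambda[u]<\infty,\ \int_{\R^3}q\,\dd x=4\pi N\Big\},\qquad m_N=m_N(\lambda):=\inf_{\mathscr A_N}\E_\lambda.
\end{equation*}

A basic question about this model is whether monopoles \emph{bind}: can a configuration of charge $N\geq2$ have energy at most $Nm_1$, the cost of $N$ unit monopoles infinitely far apart? The standard unit monopole is the hedgehog of 't~Hooft and Polyakov \cite{tHooft,Polyakov},
\begin{equation}\label{hedgehog}
\Phi=\varphi(r)\,\hat x,\qquad A_i=(K(r)-1)\,\hat x\times\p_i\hat x,\qquad r=|x|,\quad\hat x=x/r.
\end{equation}
For $\varphi\equiv1$, which corresponds to $\lambda=\infty$, the least energy within this ansatz is
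\begin{equation}\label{M}
M:=\min_{K\in H^1(0,\infty)}4\pi\int_0^\infty\Big(K'^2+K^2+\frac{(1-K^2)^2}{2r^2}\Big)\,\dd r.
\end{equation}
Numerically $M/4\pi\approx1.787$; see \cite{FOR}.

For $\lambda=0$, with $|\Phi|\to1$ at infinity, the Bogomolny bound $\E_\lambda\geq4\pi|N|$ \cite{Bogomolny} is attained in every charge, by a theorem of Taubes \cite{JT}. In that case the magnetic repulsion is cancelled by the attraction of the massless Higgs field \cite{Manton}. For $\lambda>0$ the Higgs field is massive, and Goldberg--Jang--Park--Wali \cite{GJPW} argued that distant like monopoles repel. Kleihaus--Kunz--Tchrakian \cite{KKT} computed axially symmetric solutions of charges $2$ and $3$ and found only a repulsive phase. As $\lambda\to\infty$, their charge-two solution has energy about $2.293\cdot4\pi$ per unit charge.

Neither argument controls general configurations at short range, and the Bogomolny bound is not sharp for $\lambda>0$. The rigorous theory for $\lambda>0$ has mostly concerned symmetric solutions and min-max critical points; see Cheng--Fadel--Lara \cite{CFL} and the survey in their introduction. The corresponding question for planar vortices belongs to the conjectures of Jaffe--Taubes \cite{JT}, and was studied at strong coupling by Rivi\`ere \cite{Riviere}. For monopoles we know of no earlier work that excludes binding for any $\lambda>0$ and any $N\geq2$.

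We exclude it in all charges at once when the coupling is large.

\begin{theorem}\label{thm}
There is $\lambda_0<\infty$ such that for every $\lambda\geq\lambda_0$ and every integer $N$ with $|N|\geq2$,
\[
m_N(\lambda)=|N|\,m_1(\lambda),\qquad\text{and}\qquad\E_\lambda[u]>|N|\,m_1(\lambda)\quad\text{for all }u\in\mathscr A_N.
\]
In particular, $\E_\lambda$ has no minimiser in $\mathscr A_N$.
\end{theorem}

The range $0<\lambda<\lambda_0$ is not settled here, and we do not compute $\lambda_0$. The proof needs no information on which configurations realise $m_1$.

The starting point is Li's proof \cite{Li} that $x/|x|$ minimises every $p$-energy. Its key step \cite[\S2]{Li} regards the Jacobian of a sphere-valued map as a flux with integer sources. Balls around the sources grow and merge while keeping a sharp credit of energy, and the error due to the unknown final centre disappears at infinity. Constructions of this kind go back to Jerrard \cite{Jerrard} and Sandier \cite{Sandier}, and we use Jerrard's growth rule. We apply the idea to 't~Hooft's magnetic flux. There is now no scale invariance, and part of the flux can be carried by the massive fields. We therefore let the credit depend on a Bogomolny multiplier read off from the hedgehog, and obtain it by running the construction backwards. This shows that a configuration of low energy consists mostly of separated unit monopoles. An electrostatic estimate shows that these repel. Finally, replacing the most isolated ones by exact hedgehogs makes all errors proportional to the number of \emph{missing} unit monopoles rather than to $N$.

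\medskip
\noindent{\bf Organisation.} The ball construction occupies \S\ref{sec:balls}. Two lemmata follow, on the radial profile in \S\ref{sec:profile} and on isolated monopoles in \S\ref{sec:isolated}. The electrostatic estimate is in \S\ref{sec:repulsion}, and Theorem~\ref{thm} is deduced in \S\ref{sec:conclusion}. The regularity Lemma~\ref{lem:reg} is proved in the appendix.

\medskip
\noindent{\bf Notation.} Repeated indices are summed. $\B_r(a)$ is the open ball with centre $a$ and radius $r$, and $\B_r=\B_r(0)$. We put $e_0:=e-V$ and write $E(\Omega)$, $E_0(\Omega)$, $Q(\Omega)$ for the integrals of $e$, $e_0$, $q$ over $\Omega$. The Coulomb field is $g_0(x):=x/|x|^3$. The letter $C$ denotes absolute constants; in particular they depend on neither $\lambda$ nor $N$.

\section{Flux lower bound for the energy}\label{sec:balls}

We first recall some standard identities. Clearly $|q|\leq e_0$. The Bianchi identity $D_iH_i=0$ gives $q=\p_i(\Phi\cdot H_i)$. Using cut-off functions, it follows that the charge is unchanged if we add to $\Phi$ a field $\Psi$ with $\Psi,D\Psi\in L^2$. Where $\Phi\neq0$, put $\rho=|\Phi|$, $n=\Phi/\rho$, and
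\[
g_i:=n\cdot H_i,\qquad w_i:=\tfrac12\epsilon_{ijk}\,n\cdot(D_jn\times D_kn),\qquad f:=g+w.
\]
Then $|w|\leq\frac12|Dn|^2$, and expanding the covariant derivatives gives 't~Hooft's field in the form
\begin{equation}\label{thooft}
f_i=\tfrac12\epsilon_{ijk}\,n\cdot(\p_jn\times\p_kn)-\big(\curl(n\cdot A)\big)_i.
\end{equation}
Thus $\operatorname{div}f=0$, and the flux of $f$ through a sphere is $4\pi$ times the degree of $n$. If $\rho\geq\frac12$ outside a ball, the charge is the degree of $n$ on large spheres. Indeed, we may replace $\Phi$ by $n$ near infinity, and $w$ is integrable there.

On an open set where $\rho=1$, let $H^\perp$ be the part of $H$ orthogonal to $n$. For $0\leq\mu\leq1$,
\begin{equation}\label{bog}
e_0-\mu q=\tfrac12|g|^2+\tfrac12|H^\perp-\mu Dn|^2+\tfrac12(1-\mu^2)|Dn|^2\geq\tfrac12|g|^2+(1-\mu^2)|w|.
\end{equation}

The main result of this section counts unit monopoles, with an error independent of $N$.

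\begin{proposition}\label{prop:balls}
For each $\gamma>0$ there is $L_\gamma\geq2$ such that, for all $S\geq L\geq L_\gamma$, the following holds with a constant $C_*=C_*(\gamma,L,S)$. Let $A$ be smooth, let $\Phi$ be bounded and locally Lipschitz, and let $E_0(\R^3)<\infty$ and $Q(\R^3)=4\pi N$ with $N\geq1$. Suppose that $\Phi$ is smooth and of unit length outside finitely many closed balls, whose radii have sum $\ell$. Put
\[
\D:=E_0(\R^3)-NM+15\ell.
\]
Then $\D\geq0$, and there are at least $N-C_*\D$ balls $B$, with radii at most $L$ and centres at mutual distance at least $2S$, such that $\Phi$ has unit length and degree one on $\p B$ and
\begin{equation}\label{unit}
E_0(B)\geq M-\gamma,\qquad|Q(B)-4\pi|\leq\gamma.
\end{equation}
\end{proposition}

The multiplier in \eqref{bog} is supplied by the next lemma, proved in \S\ref{sec:profile}.

\begin{lemma}\label{lem:profile}
Problem \eqref{M} has a minimiser $K$ with $0<K<1$ on $]0,\infty[$ and the following properties, where $\mu:=-K'/K$ and $v_0:=1-K^2$.
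\begin{enumerate}
\item $0\leq\mu<1$, $\mu'>0$, $\mu(\infty)=1$, and $v_0/r^2=\mu'+1-\mu^2$.
\item The function $\cc(s):=\int_0^s\big(1-\mu^2-\frac{v_0^2}{2r^2}\big)\dd r$ satisfies $\cc(s)\leq s$ and $\cc(\infty)=\frac M{4\pi}-1>0$.
\item Let $s$ exceed an absolute constant and let $\lambda,\tau>0$. There is a \emph{model} in $\mathscr A_1$ with energy at most $M+s^{-2}$, such that $D\Phi=0$ and $f=g_0$ outside $\B_s$. Its Higgs field vanishes only at $0$, satisfies $|\Phi|\leq1$, and has unit length outside a ball about $0$ whose radius and energy are at most $\tau$. In particular, $m_1\leq M$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:balls}]
There are five steps.

\step1 Two intersecting closed balls lie in a closed ball whose radius is the sum of their radii. By repeating this operation we may assume that the given balls are disjoint. We call them \emph{cores}. Let $d(B)$ be the degree of $\Phi$ on $\p B$, and $\ell(B)$ the sum of the radii of the cores in $B$. The degrees of the cores add up to $N$, so $\ell>0$.

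Starting from the cores at time $t=0$, we evolve a finite family of closed balls whose radii satisfy $r(B)\geq|d(B)|t$. A ball with strict inequality waits. A ball with equality grows concentrically, keeping equality. When balls touch, we apply the above operation until the family is disjoint again. Each ball produced by such a \emph{merger} contains some of the previous balls, its \emph{constituents}. These have disjoint interiors, and their radii and degrees add up to its own. Hence $r(B)\geq|d(B)|t$ is preserved. There are finitely many mergers.

Stop at a time $T>5S$ so large that $\cc(T)\geq0$ and $4\pi N(\mu(T)+\cc(T))\geq NM-\ell$. The radii at time $T$ have sum at least $NT$.

\step2 We now undo this history with a new parameter $s$, which decreases from $T$. A ball of radius $r$ at parameter $s$ has \emph{weight} $\theta:=r/s$. If the last operation that produced it was growth, we shrink it concentrically, keeping $\theta$ fixed, until that growth is undone. If it was a merger, we replace the ball at once by its constituents. If the ball is a core, we discard it.

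A ball met at parameter $s$ was present in Step~1 at some time $t\leq s$. This is true at $s=T$ and passes to constituents. It also persists during shrinking. Indeed, the ball then had radius $|d|t$ at a time $t\leq s$, so $\theta\leq|d|$, and it reaches a smaller radius $|d|t'$ at parameter $|d|t'/\theta\geq t'$.

For all but finitely many $s\in\,]0,T[$ we obtain a family $\F(s)$ of disjoint shrinking balls, whose boundaries avoid the cores. It has three properties.
\begin{enumerate}
\item[(a)] Every ball has $0<\theta\leq|d|$.
\item[(b)] The total weight is at least $N-\ell/s$.
\item[(c)] If $s<s'$, each $B\in\F(s)$ descends from some $B'\in\F(s')$, and $B'$ contains the concentric dilate $(s'/s)B$. The descendants of $B'$ in $\F(s)$ have total weight at most that of $B'$.
\end{enumerate}
For (b), note that splitting preserves total weight, and a core of radius $r$ discarded before $s$ is reached has weight at most $r/s$. For (c), passing at parameter $\sigma\leq s'$ from a ball of weight $\theta_1$ to a constituent of weight $\theta_2$ moves the centre by at most $\sigma(\theta_1-\theta_2)$. So the centres of $B$ and $B'$ are at distance at most $s'(\theta(B')-\theta(B))$.

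\step3 To a ball $B$ of weight $\theta$ at parameter $s$, assign
\[
Y(B):=\int_B\big(e_0-\mu(s)q\big)\,\dd x-4\pi\theta\,\cc(s)+4\pi\ell(B).
\]
The integrand is nonnegative. Hence $Y\geq0$ for a core, because $\theta\,\cc(s)\leq\theta s=\ell(B)$. Also, $Y$ of a merged ball is at least the sum of $Y$ over its constituents.

For a shrinking ball, write $Q(B)=4\pi\theta v$. The fluxes of $g$ and $w$ through $\p B$ are $4\pi\theta v$ and $4\pi(d-\theta v)$. By \eqref{bog} and the Cauchy--Schwarz inequality on $\p B$,
\begin{align*}
\frac{\dd Y}{\dd s}&=\theta\int_{\p B}(e_0-\mu q)-\mu'Q(B)-4\pi\theta\,\cc'\\
&\geq4\pi\theta\Big(\frac{v^2}{2s^2}+(1-\mu^2)|d-\theta v|-\mu'v-\cc'\Big)=:4\pi\theta\,\omega.
\end{align*}
By Lemma~\ref{lem:profile}(1) and the definition of $\cc$,
\begin{equation}\label{omega}
\omega=\frac{(|v|-v_0)^2}{2s^2}+\mu'\,(|v|-v)+(1-\mu^2)\big(|d-\theta v|+|v|-1\big).
\end{equation}
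All three terms are nonnegative, since (a) gives $|d-\theta v|\geq|d|(1-|v|)_+\geq1-|v|$.

It follows that $Y\geq0$ for every ball in the process. Summing over the whole history,
\begin{equation}\label{defect}
4\pi\int_0^T\sum_{B\in\F(s)}\theta\omega\,\dd s\leq E_0(\R^3)-4\pi N\mu(T)-4\pi N\cc(T)+4\pi\ell\leq\D-\ell.
\end{equation}
In particular $\ell\leq\D$.

\step4 Fix $\epsilon\in\,]0,\frac14[$. Call a ball of $\F(s)$ \emph{regular} if $d=1$, $1-\epsilon\leq\theta\leq1$ and $|v-v_0(s)|\leq\epsilon$. There is $\kappa=\kappa(\epsilon,L,S)>0$ such that $\omega\geq\kappa$ for all other balls, provided $L/2\leq s\leq5S$.

To see this, note that on this interval $\mu'$, $1-\mu^2$, $v_0$ and $1-v_0$ are bounded below by positive numbers. If $\omega$ is small, the first two terms in \eqref{omega} force $v$ to be close to $v_0$. For $0<v<1$, the last bracket in \eqref{omega} is at least $v$ if $d<0$, is at least $1-v$ if $d\geq2$, and equals $(1-\theta)v$ if $d=1$. This proves the assertion.

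\step5 By \eqref{defect} we can choose $s\in\,]L/2,L[$ and $s'\in\,]4S,5S[$ at which $\sum\theta\omega\leq\D$. At both parameters the irregular balls have total weight at most $\D/\kappa$. Keep those $B\in\F(s)$ that are regular, descend from a regular ball of $\F(s')$, and have $\ell(B)\leq\epsilon$. A regular ball has weight at most one, so by (b) and (c) we keep at least
\[
N-\ell-2\D/\kappa-\ell/\epsilon\geq N-C_*\D
\]
balls. Their weights exceed $\frac12$, so their ancestors in $\F(s')$ are distinct. By (c), their centres are at least $2S$ apart. Finally, $Y(B)\geq0$ gives
\[
E_0(B)\geq4\pi\theta\big(\cc(s)+\mu(s)v\big)-4\pi\epsilon,\qquad Q(B)=4\pi\theta v.
\]
As $s\to\infty$ we have $v_0\to1$ and $4\pi(\cc+\mu)\to M$. So \eqref{unit} holds if $\epsilon$ is small and $L$ is large in terms of $\gamma$.
\end{proof}

\section{A lemma on the radial profile}\label{sec:profile}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
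A minimiser exists by the direct method. Replacing it by $\min\{|K|,1\}$, we may assume $0\leq K\leq1$. Finite energy forces $K(0)=1$ and $K(\infty)=0$. The Euler--Lagrange equation is
\[
K''=K(1-G),\qquad G:=(1-K^2)/r^2.
\]
Uniqueness for this equation gives $K>0$. Also $K<1$ for $r>0$, since $K''=1$ wherever $K=1$.

If $K'$ were positive somewhere, there would be a local minimum $r_1$ and a local maximum $r_2>r_1$ with $K(r_2)>K(r_1)$. The equation gives $G(r_1)\leq1\leq G(r_2)$, while the definition of $G$ gives $G(r_2)<G(r_1)$. Hence $\mu\geq0$. The equation now reads $\mu'=\mu^2-1+G$.

Put $y:=1-K^2+rKK'=-\frac12r^3G'$. A direct computation gives
\[
y'+\frac{K^2}{r}\,y=K^2\big(\mu(1-K^2)+r(1+\mu^2)\big)>0.
\]
The integrating factor $\exp\int_1^rK^2t^{-1}\dd t$ tends to zero as $r\to0$. Since $K'\in L^2$, $y$ is bounded along a sequence $r\to0$. Therefore $y>0$, that is, $G'<0$.

Now $\mu''=2\mu\mu'+G'$. If $\mu'\leq0$ at some point, then $\mu'$ is negative and decreasing afterwards, which contradicts $\mu\geq0$. So $\mu'>0$. If $\mu$ reached $1$, the inequality $\mu'\geq\mu^2-1$ would make it blow up at a finite radius. Thus $\mu$ has a limit, and the equation shows that the limit is $1$. This proves (1), and shows that $K$ and $K'$ decay exponentially.

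The bound $\cc(s)\leq s$ is clear. By (1),
\[
(\cc+\mu v_0)'=K'^2+K^2+\frac{v_0^2}{2r^2},
\]
so $\cc(\infty)+1=M/4\pi$. This exceeds $1$ because $\int(K'^2+K^2)\geq-2\int KK'=1$. Hence (2) holds.

For (3), use \eqref{hedgehog}. Cut $K$ off so that it vanishes for $r\geq s$; the cost is exponentially small in $s$. Next, cut $1-K$ off near $0$; the cost is arbitrarily small because $K'$ and $(1-K)/r$ lie in $L^2$. Finally take $\varphi(r)=\varphi_1(r/t)$, where $0<\varphi_1\leq1$, $\varphi_1(r)=r$ near $0$, and $\varphi_1=1$ for $r\geq1$. For small $t$, the energy in $\B_t$ is $O(t+\lambda t^3)$.
\end{proof}

\section{A lemma on isolated monopoles}\label{sec:isolated}

\subsection{Reduced configurations}

From now on $\lambda\geq4$. Call a finite-energy configuration \emph{reduced} if
\begin{equation}\label{higgs}
|\Phi|\leq1\qquad\text{and}\qquad D_iD_i\Phi=-\tfrac\lambda2(1-|\Phi|^2)\Phi.
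\end{equation}
Every $u\in\mathscr A_N$ can be replaced by a reduced element of $\mathscr A_N$ with no greater energy. To see this, fix $A$ and minimise over $\Phi\in H^1_{\rm loc}$ of charge $N$. Projecting $\Phi$ onto the unit ball preserves the charge and does not increase the energy. The charge is continuous under weak $L^2$-convergence of $D\Phi$, since $H$ is fixed. So there is a minimiser with $|\Phi|\leq1$. Compactly supported variations preserve the charge, so it solves \eqref{higgs} and is smooth.

\begin{lemma}\label{lem:reg}
There is an absolute constant $\ve_*>0$ such that reduced configurations have the following properties.
\begin{enumerate}
\item If $E(\B_2(x))\leq\ve_*$, then $\rho\geq\frac12$ on $\B_1(x)$ and $\int_{\B_{1/2}(x)}|D\Phi|^4\leq CE(\B_2(x))^2$.
\item For each $\delta\in\,]0,\frac12[$ there is $\lambda(\delta)$ such that, for $\lambda\geq\lambda(\delta)$, we have $\rho(x)>1-\delta$ at every point $x$ as in {\rm(1)}. Moreover, for every $Z\subset\{\rho\leq1-\delta\}$, the set $Z$ can be covered by finitely many balls whose radii have sum at most $\delta E(Z^+)$. Here $Z^+$ is the $2$-neighbourhood of $Z$.
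\end{enumerate}
\end{lemma}

An absolute constant $\ve_0\leq\min\{\ve_*,\frac1{10}\}$ will be fixed in the proof of Lemma~\ref{lem:isolated}. We call $x$ \emph{light} if $E(\B_2(x))\leq\ve_0$. At light points,
\begin{equation}\label{light}
e\geq\tfrac12|g|^2+\tfrac14|w|.
\end{equation}

\subsection{Cutting and gluing}\label{subsec:glue}

A configuration is \emph{abelian} on an open set if $\rho=1$ and $D\Phi=0$ there. Then $H_i=f_i\Phi$ and $e=\frac12|f|^2$. Such a configuration amounts to an oriented plane bundle $\Phi^\perp$ with a connection whose curvature is given by $f$.

Consider a spherical shell, or the complement of finitely many disjoint closed balls. On such a set, every smooth divergence-free field with fluxes in $4\pi\mathbb Z$ is the field $f$ of an abelian configuration on some $SO(3)$-bundle. On a shell, two abelian configurations with the same $f$ are gauge equivalent. Since all $SO(3)$-bundles over $\R^3$ are trivial, we may patch configurations along any shell where both are abelian with the same field.

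Let $\Sigma$ be a shell of width one consisting of light points of a reduced configuration. Let $\chi$ be a radial cut-off with $|\na\chi|\leq C$, equal to $0$ near one boundary sphere and to $1$ near the other. Put
\[
\Phi':=\big((1-\chi)\rho+\chi\big)n,\qquad A_i':=A_i-\chi\,n\times D_in.
\]
Then $|\Phi'|\geq\rho$ and $D'n=(1-\chi)Dn$, so the new configuration is abelian where $\chi=1$. Its field $f$ is unchanged, by \eqref{thooft}. Since $D_iD_jn-D_jD_in=F_{ij}\times n$, we have $|H'|\leq C(|H|+|Dn|+|Dn|^2)$. Also $(1-\rho)^2\leq CV$. Thus $e'\leq C(e+|D\Phi|^4)$, and Lemma~\ref{lem:reg}(1) gives
\begin{equation}\label{cut}
\int_\Sigma e'\leq CE(\Sigma^+).
\end{equation}

\subsection{The energy of an isolated monopole}

\begin{lemma}\label{lem:isolated}
There is an absolute constant $L_*$ with the following property. Let $u$ be reduced and $L\geq L_*$. Suppose that all points of $\{L+2\leq|x|\leq R\}$ are light, and that $n$ has degree one on the spheres in this shell. Put
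\[
z(r):=E(\B_r)+\frac{2\pi}r-m_1.
\]
\begin{enumerate}
\item On $[L+2,R]$, the function $z$ is nondecreasing and $z(r)\geq-C(L/r)^{6/5}$.
\item Let $L+2\leq s\leq R/8$ and $\tau>0$. There is a configuration $u'$, gauge equivalent to $u$ outside $\B_{4s}$, with
\[
\E_\lambda[u']\leq\E_\lambda[u]+M-m_1+C\big(z(8s)-z(s)\big)+C(L/s)^{6/5}.
\]
It is a model from Lemma~\ref{lem:profile}{\rm(3)} on $\B_{2s}$, is abelian on $\{s<|x|<4s-1\}$, and is obtained as in \eqref{cut} on $\{4s-1\leq|x|\leq4s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three steps.

\step1 On the light shell, define
\[
\xi:=\big(e-\tfrac12|g|^2\big)+\tfrac12|g-g_0|^2-w\cdot g_0,\qquad h:=f-g_0.
\]
The field $h$ is divergence-free with zero flux. Since $f$ has flux $4\pi$, we have $z'(r)=\int_{\p\B_r}\xi$. By \eqref{light},
\[
\xi\geq\tfrac12\big(e-\tfrac12|g|^2\big)+\tfrac12|g-g_0|^2\geq0,\qquad e\leq C\big(\xi+|x|^{-4}\big).
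\]
So $z$ is nondecreasing. If $\B_2(x)$ lies in the shell, then $a=E(\B_2(x))$ is at most $\ve_0$ and at most $C\int_{\B_2(x)}\xi+C|x|^{-4}$. Hence $a^2\leq C\ve_0\int_{\B_2(x)}\xi+C|x|^{-8}$. Summing Lemma~\ref{lem:reg}(1) over a covering of bounded overlap gives, for $L+2\leq s<s'\leq R$,
\begin{equation}\label{w}
\int_{s+2<|x|<s'-2}|w|^2\leq C\ve_0\big(z(s')-z(s)\big)+Cs^{-5}.
\end{equation}
We also record that
\begin{equation}\label{h}
|h|^2\leq\tfrac{51}{50}|g-g_0|^2+51|w|^2\leq\tfrac{51}{25}\,\xi+51|w|^2.
\end{equation}

\step2 Make $u$ abelian near $\p\B_r$ by applying \eqref{cut} on $\{r-1\leq|x|\leq r\}$. Continue $f$ outside $\B_r$ as $g_0+h''$, where $h''$ is the gradient of the decaying harmonic function with normal derivative $h\cdot\hat x$. This datum has mean zero, so only spherical harmonics of order $j\geq1$ occur. A component $\sigma_j$ of order $j$ contributes $\frac r{j+1}\int_{\p\B_r}\sigma_j^2$ to $\int|h''|^2$. Moreover, $h''$ is orthogonal to $g_0$ in $L^2$.

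The continued field is divergence-free across $\p\B_r$. It can be smoothed there, at arbitrarily small cost, by mollifying a vector potential of its zero-flux part. By \S\ref{subsec:glue} we obtain elements of $\mathscr A_1$, abelian outside $\B_r$, whose energies exceed by as little as we please the number
\begin{equation}\label{ext}
E(\B_r)+\frac{2\pi}r+\frac r4\int_{\p\B_r}|h|^2+CE\big(\{r-3<|x|<r+2\}\big).
\end{equation}
So \eqref{ext} is at least $m_1$.

Put $y=-z$ and $\Delta=y(s)-y(2s)\geq0$, where $L+2\leq s\leq R/2$. Note that $E(\B_{2s}\setminus\B_s)=\Delta+\pi/s$. Integrate the inequality just obtained against $\dd r/r$ over $[s+3,2s-2]$. By \eqref{w} and \eqref{h},
\[
y(2s)\log\frac{2s-2}{s+3}\leq\Big(\frac{51}{100}+C\ve_0+\frac Cs\Big)\Delta+\frac C{s^2}.
\]
Since $0.51<\frac34\log2$, we can fix $\ve_0$ small and $L_*$ large so that $y(2s)\leq\frac34\Delta+Cs^{-2}$. This implies
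\[
y(2s)\leq\tfrac37\,y(s)+Cs^{-2}.
\]
Now $y(L+2)\leq m_1\leq M$ and $\frac37<2^{-6/5}$. Iteration and monotonicity prove (1).

\step3 Put $\Delta=z(8s)-z(s)$. On $\{2s<|x|<3s\}$, write $h=\curl\alpha$ with $\alpha$ smooth and $\|\alpha\|_{L^2}\leq Cs\|h\|_{L^2}$. Cutting off $\alpha$ yields a divergence-free field $h'$ that vanishes on $\B_{2s}$ and equals $h$ for $|x|\geq3s$. By \eqref{w} and \eqref{h}, $\int_{\B_{4s}}|h'|^2\leq C\Delta+Cs^{-2}$.

Use the model on $\B_{2s}$, and the abelian configuration with field $g_0+h'$ on $\{s<|x|<4s-1\}$. Join it to $u$ by \eqref{cut}, which costs at most $C\Delta+Cs^{-2}$. Since $h'$ has zero flux, it is orthogonal to $g_0$. The new energy in $\B_{4s}$ is therefore at most
\[
M-\frac{2\pi}{4s}+C\Delta+Cs^{-2}.
\]
The old energy there is $m_1-\frac{2\pi}{4s}+z(4s)$. So (2) follows from (1).
\end{proof}

\section{Repulsion between separated monopoles}\label{sec:repulsion}

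Fix $\gamma:=\ve_0/4$ and $L:=\max\{L_\gamma,L_*\}$. An absolute constant $S\gg L$ will be fixed in Proposition~\ref{prop:repulsion}. Throughout this section $u$ is reduced and has charge $N\geq2$.

\subsection{Geometric set up}

\begin{definition}
A ball $\B_S(a)$ is \emph{rich} if $E(\B_S(a))\geq m_1+\ve_0/2$. It is \emph{clean} if it is not rich, $E(\B_S(a)\setminus\B_L(a))\leq\ve_0$, and $n$ has degree one on $\p\B_r(a)$ for $L+2\leq r\leq S-2$. A \emph{packing} is a finite, possibly empty, family of disjoint balls of radius $S$, each of which is rich or clean.
\end{definition}

The degree is defined here because the points of these spheres are light.

Fix a packing of $J$ balls, and let $a_l$ be the centres of its clean balls. A point is \emph{stray} if it is not light and lies in none of the balls $\B_{L+2}(a_l)$. Let $O$ be the union of the rich balls of the packing and of all $\B_2(y)$ with $y$ stray. Among those $\B_2(y)$ that miss the rich balls, choose a maximal disjoint family. Let $I$ be its cardinality plus the number $J_{\rm rich}$ of rich balls. Then $O$ is covered by $I$ balls of radius $2S$, and
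\begin{equation}\label{O}
E(O)\geq J_{\rm rich}\,m_1+\tfrac12\ve_0I.
\end{equation}
Define the \emph{isolation radius}
\[
R_l:=\dist\big(a_l,\ O\cup\{a_k:k\neq l\}\big)\geq S-4\geq S/2.
\]
It is finite, as otherwise all points outside $\B_{L+2}(a_l)$ would be light and $N$ would equal $1$. The balls $\B_{R_l/2}(a_l)$ are disjoint and miss $O$. Lemma~\ref{lem:isolated} applies at $a_l$ with $R=R_l/2$; we write $z_l$ for the corresponding function.

By comparing volumes, for each $x\in\R^3$ and $R>0$,
\begin{equation}\label{count}
\#\big\{l:\ R\leq R_l<2R,\ |x-a_l|\leq5R_l\big\}\leq C.
\end{equation}

\subsection{An electrostatic inequality}

\begin{proposition}\label{prop:repulsion}
There is an absolute constant $S$ such that every packing satisfies
\[
\E_\lambda[u]\geq Jm_1+\sum_l\frac1{R_l}+\frac{\ve_0}4I.
\]
\end{proposition}

\begin{proof}
As in Onsager's lemma \cite{Onsager}, we test against potentials of charges spread over spheres. Let $\sigma\in\,]0,\frac18[$ be an absolute constant, to be chosen before $S$. Put $r_l=\sigma R_l$ and
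\[
\psi_l(x):=\Big(\frac1{\max\{|x-a_l|,r_l\}}-\frac1{4R_l}\Big)_+,\qquad\psi:=\sum_l\psi_l,\qquad\psi^l:=\psi-\psi_l.
\]
The constants $C$ below do not depend on $\sigma$ or $S$.

\step1 Suppose that $x\in\B_{R_l/4}(a_l)$ lies in the support of $\psi_k$, with $k\neq l$. Then $\frac34\max\{R_k,R_l\}\leq|x-a_k|\leq4R_k$. Summing over dyadic sizes with \eqref{count}, we obtain
\begin{equation}\label{psi}
|\na\psi^l|\leq CR_l^{-2}\quad\text{on }\B_{R_l/4}(a_l).
\end{equation}
In the same way, $\psi\leq C/S$ and $|\na\psi|\leq C/S^2$ outside $\bigcup_l\B_{R_l/2}(a_l)$, and $|\na\psi|\leq C(\sigma S)^{-2}$ everywhere.

The measure $-\Delta\psi_l/4\pi$ is the uniform probability measure on $\p\B_{r_l}(a_l)$ minus that on $\p\B_{4R_l}(a_l)$. Since $\psi\geq0$, \eqref{psi} gives $\int\na\psi\cdot\na\psi_l\leq4\pi\psi(a_l)+C\sigma/R_l$. Hence
\begin{equation}\label{dir}
\int_{\R^3}|\na\psi|^2\leq4\pi\sum_l\psi(a_l)+C\sigma\sum_l\frac1{R_l}.
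\end{equation}

\step2 Let $\zeta:=\min\{1,4\dist(\cdot,O)/S\}$, with $\zeta=1$ if $O$ is empty. Let $\chi_l$ equal $1$ on $\B_{r_l}(a_l)$ and vanish outside $\B_{2r_l}(a_l)$, with $0\leq\chi_l\leq1$ and $|\na\chi_l|\leq C/r_l$. Put
\[
\phi:=\zeta\psi-\sum_l\chi_l\big(\psi^l-\psi^l(a_l)\big).
\]
This is a compactly supported Lipschitz function. It vanishes on $O$ and equals $\psi(a_l)$ on $\B_{r_l}(a_l)$.

On $\B_{2r_l}(a_l)$ we have $|\na(\phi-\psi)|\leq CR_l^{-2}$ and $|\na\psi|\leq C|x-a_l|^{-2}$. The set $\{\zeta<1\}$ misses every $\B_{R_l/2}(a_l)$ and has volume at most $CIS^3$. On it $|\na\phi|\leq C/S^2$. Therefore
\begin{equation}\label{dir2}
\int_{\R^3}|\na\phi|^2\leq\int_{\R^3}|\na\psi|^2+C\sigma\sum_l\frac1{R_l}+\frac{CI}S.
\end{equation}

\step3 Let $\Omega$ be the complement of $O\cup\bigcup_l\B_{r_l}(a_l)$. For large $S$, we have $r_l>L+2$ and $|\na\phi|\leq\frac14$. All points of $\Omega$ are then light, and \eqref{light} gives
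\[
e\geq-f\cdot\na\phi-\tfrac12|\na\phi|^2\qquad\text{on }\Omega.
\]
The field $f$ is divergence-free near $\Omega$ and has flux $4\pi$ through each $\p\B_{r_l}(a_l)$. So $-\int_\Omega f\cdot\na\phi=4\pi\sum_l\psi(a_l)$. By \eqref{dir} and \eqref{dir2},
\[
E(\Omega)\geq2\pi\sum_l\psi(a_l)-C\sigma\sum_l\frac1{R_l}-\frac{CI}S.
\]

We have $\psi_l(a_l)=\frac1{r_l}-\frac1{4R_l}$. If $R_l=|a_l-a_k|$ for some $k$, then $\psi_l(a_k)=\frac3{4R_l}$. Otherwise $a_l$ lies within $5R_l$ of the centre of one of the $I$ balls covering $O$. By \eqref{count}, the sum of $1/R_l$ over these remaining $l$ is at most $CI/S$. Hence
\[
E(\Omega)\geq\sum_l\frac{2\pi}{r_l}+(\pi-C\sigma)\sum_l\frac1{R_l}-\frac{CI}S.
\]
Fix $\sigma$ with $C\sigma\leq1$. Then fix $S$ so large that $C/S\leq\ve_0/4$ and that Lemma~\ref{lem:isolated}(1) yields
\begin{equation}\label{zl}
z_l(r_l)\geq-1/R_l.
\end{equation}
Adding $E(\B_{r_l}(a_l))=m_1-2\pi/r_l+z_l(r_l)$ over $l$, together with \eqref{O}, completes the proof.
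\end{proof}

\section{Conclusion}\label{sec:conclusion}

Replacing $\Phi$ by $-\Phi$ reverses the charge, so we take $N\geq2$. The constants $\gamma$, $L$, $S$, and hence $C_*$, are now absolute. Put $\eta:=1/(4C_*)$.

\subsection{The strict inequality}

Suppose that some $u\in\mathscr A_N$ has $\E_\lambda[u]\leq Nm_1$. We may assume that $u$ is reduced. We shall reach a contradiction for $\lambda$ larger than an absolute constant.

\step1 By Proposition~\ref{prop:repulsion}, a packing has fewer than $N$ balls. Indeed, for a nonempty packing the last two terms there have a positive sum. Choose a packing with the largest possible number $J$ of balls, and put
\[
P:=N-J\geq1.
\]
The same proposition and $m_1\leq M$ give
\begin{equation}\label{P1}
\sum_l\frac1{R_l}+J_{\rm rich}\leq CP.
\end{equation}
The rich balls and the balls $\B_{R_l/2}(a_l)$ are disjoint, so $\sum_lz_l(R_l/2)\leq Pm_1+4\pi\sum_lR_l^{-1}$. With \eqref{zl} and the monotonicity of $z_l$, this yields
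\begin{equation}\label{P2}
\sum_l|z_l(R_l/2)|\leq CP.
\end{equation}

\step2 Let $k\in\mathbb N$ and $R_*\geq8^{k+1}S$ be chosen below, and put $\mathcal S:=\{l:R_l\geq R_*\}$. For $l\in\mathcal S$, one of the radii $s_l\in\{8^{-j}R_l/2:1\leq j\leq k\}$ satisfies
\[
z_l(8s_l)-z_l(s_l)\leq\frac1k\big(z_l(R_l/2)-z_l(8^{-k}R_l/2)\big).
\]
Apply Lemma~\ref{lem:isolated}(2) with $s=s_l$ at each $a_l$, $l\in\mathcal S$. The modified balls are disjoint, and we obtain $u'=(A',\Phi')\in\mathscr A_N$. By Lemma~\ref{lem:isolated}(1), \eqref{P1} and \eqref{P2},
\[
\E_\lambda[u']\leq Nm_1+|\mathcal S|(M-m_1)+\Big(\frac Ck+C_kR_*^{-1/5}\Big)P,
\]
where $C_k$ depends only on $k$. Fix $k$, and then $R_*$, so that the last term is at most $\eta P$. Since $|\mathcal S|\leq N$ and $m_1\leq M$,
\begin{equation}\label{uprime}
\E_\lambda[u']\leq NM+\eta P.
\end{equation}
From here on, $k$ and $R_*$ are absolute constants.

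By \eqref{P1}, $N-|\mathcal S|=P+J_{\rm rich}+\#\{l:R_l<R_*\}\leq CP$. Also $E(\B_{s_l}(a_l))\geq m_1-C/R_l$ for $l\in\mathcal S$. So the energy of $u$ satisfies
\begin{equation}\label{outside}
E\Big(\R^3\setminus\bigcup_{l\in\mathcal S}\B_{s_l}(a_l)\Big)\leq CP.
\end{equation}

\step3 Let $\delta\in\,]0,\frac12[$ and $\lambda\geq\lambda(\delta)$. Choose the models in Step~2 with $N\tau\leq\delta$. Outside their small central balls, $|\Phi'|<1$ can hold only outside $\bigcup_{l\in\mathcal S}\B_{4s_l-1}(a_l)$, and there $|\Phi'|\geq|\Phi|$.

Two facts follow. By \eqref{cut} and \eqref{outside}, the energy of $u'$ on $\{|\Phi'|<1\}$ is at most $CP$. By Lemma~\ref{lem:reg}(2) and \eqref{outside}, the set $\{|\Phi'|\leq1-\delta\}$ is covered by finitely many closed balls of total radius $\ell\leq C\delta P$.

Put
\[
\widetilde\Phi:=\frac{\Phi'}{\max\{|\Phi'|,1-\delta\}}.
\]
The pair $(A',\widetilde\Phi)$ has charge $N$. Moreover $|D'\widetilde\Phi|\leq(1-\delta)^{-1}|D'\Phi'|$, and $D'\widetilde\Phi=D'\Phi'$ almost everywhere on $\{|\Phi'|=1\}$. By \eqref{uprime}, Proposition~\ref{prop:balls} applies to this pair with
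\[
\D\leq\eta P+C\delta P.
\]
Fix $\delta$ so small that $C\delta\leq\eta$ and $(1-\delta)^2(M-\gamma)\geq M-\ve_0/2$, and set $\lambda_0:=\max\{4,\lambda(\delta)\}$. We obtain at least $N-P/2$ balls $B_i$ as in that proposition. Let $b_i$ be their centres. The balls $\B_S(b_i)$ are disjoint.

\step4 Suppose that $\B_S(b_i)$ meets $\B_{4s_l}(a_l)$ for some $l\in\mathcal S$. Then $B_i\subset\B_{R_l/2}(a_l)$, where $\widetilde\Phi$ vanishes only at $a_l$. Since the degree on $\p B_i$ is one, $a_l\in B_i$. So this happens for at most $|\mathcal S|$ indices $i$. Discard them.

Each remaining ball $\B_S(b_i)$ misses all $\B_S(a_l)$ with $l\in\mathcal S$, and on it $u'$ is gauge equivalent to $u$. We claim that it is rich or clean for $u$. Suppose that it is not rich. By \eqref{unit}, $E(B_i)\geq(1-\delta)^2(M-\gamma)\geq M-\ve_0/2$. Since $m_1\leq M$, we get
\[
E\big(\B_S(b_i)\setminus B_i\big)\leq\ve_0.
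\]
Thus the points with $L+2\leq|x-b_i|\leq S-2$ are light, and $\widetilde\Phi=n$ there by Lemma~\ref{lem:reg}(2). By \eqref{light}, there is $r\in[L+2,L+3]$ with $\int_{\p\B_r(b_i)}|w|\leq4\ve_0$. The flux of $g$ through this sphere is the value of $Q(\B_r(b_i))$ for $(A',\widetilde\Phi)$. By \eqref{unit} and $|q|\leq e_0$, it differs from $4\pi$ by at most $\gamma+4\ve_0$. The flux of $f$ therefore differs from $4\pi$ by less than $1$, and the degree is one. This proves the claim.

The remaining balls $\B_S(b_i)$ and the balls $\B_S(a_l)$, $l\in\mathcal S$, form a packing with at least $N-P/2>J$ members. This contradicts the choice of $J$. Hence
\begin{equation}\label{strict}
\E_\lambda[u]>Nm_1\qquad\text{for all }u\in\mathscr A_N,\ N\geq2,\ \lambda\geq\lambda_0.
\end{equation}

\subsection{Sharpness}

It remains to show that $m_N\leq Nm_1$. Given $\epsilon>0$, take a reduced $u\in\mathscr A_1$ with energy at most $m_1+\epsilon$. All points outside some ball are light. By Lemma~\ref{lem:reg}(1), $h=f-g_0$ is square integrable there. So \eqref{ext} is at most $m_1+2\epsilon$ for suitable large $r$. We obtain $u''\in\mathscr A_1$ with energy at most $m_1+3\epsilon$, which is abelian outside $\B_r$ with field $f''=O(|x|^{-2})$.

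Place translates of $u''$ on balls $\B_{2r}(a_l)$, $1\leq l\leq N$, and let the mutual distances of the $a_l$ tend to infinity. On $\B_{3r}(a_l)$ we have $\sum_{j\neq l}f''(\cdot-a_j)=\curl\alpha_l$, with $\alpha_l\to0$ in $C^1$. Let $\chi_l$ be translates of a fixed cut-off, equal to $1$ on $\B_{2r}(a_l)$ and supported in $\B_{3r}(a_l)$. Outside $\bigcup_l\overline\B_r(a_l)$, use the abelian configuration with field
\[
\sum_lf''(\cdot-a_l)-\sum_l\curl(\chi_l\alpha_l).
\]
By \S\ref{subsec:glue}, the pieces patch to an element of $\mathscr A_N$. Distant translates of an $L^2$ field are asymptotically orthogonal, so its energy tends to $N\E_\lambda[u'']$. Thus $m_N\leq N(m_1+3\epsilon)$. Together with \eqref{strict}, this proves Theorem~\ref{thm}.\qed

\appendix
\section*{Appendix: Proof of the regularity lemma}

We follow the usual small-energy scheme for Ginzburg--Landau approximations, as in Chen--Struwe \cite{CS}. Integral estimates are used because the curvature is controlled only in $L^2$.

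\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Write $U_i=D_i\Phi$, $\Delta_A=D_iD_i$ and $\ve=\lambda^{-1/2}\leq\frac12$.

\step1 Put $e_\Phi=\frac12|U|^2+V$ and $\vartheta(x,r)=r^{-1}\int_{\B_r(x)}e_\Phi$. By \eqref{higgs},
\[
\p_i\big(U_i\cdot U_j-\delta_{ij}e_\Phi\big)=U_i\cdot(F_{ij}\times\Phi).
\]
Suppose that $E(\B_1(x))\leq a$. Testing with the radial vector field about $x$ gives, for $r\leq1$,
\[
\p_r\vartheta\geq\frac2{r^2}\int_{\B_r(x)}V-C\sqrt{\frac{a\vartheta}r}.
\]
Consequently, for $0<r\leq r'\leq1$,
\begin{equation}\label{mono}
\sqrt{\vartheta(x,r)}\leq\sqrt{\vartheta(x,r')}+C\sqrt{ar'},\qquad\vartheta(x,r)\leq Ca,\qquad\int_0^1\int_{\B_t(x)}V\,\frac{\dd t}{t^2}\leq Ca.
\end{equation}

\step2 Commuting covariant derivatives gives
\[
|DU|^2=|\Delta_A\Phi|^2+\tfrac12\sum_{i,j}|F_{ij}\times\Phi|^2+\p_i\big(U_j\cdot D_jU_i-U_i\cdot D_jU_j\big)-U_j\cdot(F_{ij}\times U_i).
\]
For a cut-off function $\chi$, it follows that
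\begin{equation}\label{boch}
\int\chi^2|DU|^2\leq C\int\chi^2\big(|\Delta_A\Phi|^2+|H|^2+|H||U|^2\big)+C\int|\na\chi|^2|U|^2.
\end{equation}
Next, $\int\chi^2|U|^4=-\int\Phi\cdot D_j(\chi^2|U|^2U_j)$ and $|\Phi|\leq1$. Hence $\int\chi^2|U|^4\leq C\int(\chi^2|DU|^2+|\na\chi|^2|U|^2)$. Inserting \eqref{boch} and absorbing,
\begin{equation}\label{L4}
\int\chi^2|U|^4\leq C\int\chi^2\big(|\Delta_A\Phi|^2+|H|^2\big)+C\int|\na\chi|^2|U|^2.
\end{equation}

Suppose that $E(\B_1(x))\leq\Gamma$. Use \eqref{L4} on $\B_{2\ve}(x)$, with $|\Delta_A\Phi|\leq\ve^{-2}$ and \eqref{mono}. This gives $\int_{\B_\ve(x)}|\na\rho|^4\leq C(1+\Gamma)/\ve$. By Morrey's embedding, there is $c(\delta,\Gamma)>0$ such that
\begin{equation}\label{clear}
\rho(x)\leq1-\delta\quad\Longrightarrow\quad\int_{\B_\ve(x)}V\geq c(\delta,\Gamma)\,\ve.
\end{equation}

\step3 Let $a=E(\B_2(x))\leq\ve_*\leq1$. For small $\ve_*$, \eqref{mono} and \eqref{clear} show that $\rho\geq\frac12$ on $\B_1(x)$. Write $\Delta_A\Phi=-\beta\Phi$, where $\beta=\frac\lambda2(1-\rho^2)$. Then $0\leq\beta\leq2|\Delta_A\Phi|$ on $\B_1(x)$, and $\p_i\beta\,\Phi\cdot U_i\leq0$. For $0\leq\chi\leq1$ supported in $\B_1(x)$, integration by parts gives
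\[
\int\chi^2|\Delta_A\Phi|^2\leq\int\chi^2\beta|U|^2+2\int\chi|\na\chi|\beta|U|.
\]
So the left-hand side is at most $C\int(\chi^2|U|^4+|\na\chi|^2|U|^2)$. By \eqref{boch} and Kato's inequality, $v:=\chi|U|$ satisfies
\[
\int|\na v|^2\leq C\int\chi^2|U|^4+Ca\big(1+\|\na\chi\|_\infty^2\big).
\]

By \eqref{mono}, $\int_{\B_t(y)}v^2\leq Cat$ for all $y$ and $t$. Comparing $v$ with its averages gives $v\leq Ct\,\mathcal M|\na v|+C\sqrt a/t$, where $\mathcal M$ is the maximal operator. Optimising in $t$, as in Hedberg \cite{Hedberg}, yields $v^2\leq C\sqrt a\,\mathcal M|\na v|$. Thus $\int v^4\leq Ca\int|\na v|^2$. For $\frac12\leq s<t\leq1$ we deduce that
\[
\int_{\B_s(x)}|U|^4\leq Ca\int_{\B_t(x)}|U|^4+\frac{Ca^2}{(t-s)^2}.
\]
Choose $\ve_*$ with $C\ve_*\leq\frac18$, and iterate along the radii $1-2^{-j}$. This proves (1).

By (1), $\rho$ is bounded in $W^{1,4}(\B_{1/2}(x))$ independently of $\lambda$, while $\int_{\B_{1/2}(x)}(1-\rho)^2\leq C/\lambda$. Morrey's embedding gives the first assertion of (2).

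\step4 Put $\Gamma=8/\delta$. Among the balls $\B_2(x)$ with $x\in Z$ and $E(\B_2(x))>\Gamma$, choose a maximal disjoint family. Their doubles cover all such $x$ and have total radius at most $\frac\delta2E(Z^+)$.

Let $Z'$ be the rest of $Z$, and let $c=c(\delta,\Gamma)$. By \eqref{mono} and \eqref{clear}, there is $r_0=r_0(\delta)\leq\frac16$ such that $E(\B_r(x))\geq cr/4$ for $x\in Z'$ and $\ve\leq r\leq r_0$. Take $\lambda$ so large that $\ve<r_0$. By the last bound in \eqref{mono}, each $x\in Z'$ has a radius $r_x\in[\ve,r_0]$ with
\[
\int_{\B_{6r_x}(x)}V\leq\frac{C\Gamma r_x}{\log(r_0/\ve)}\leq\frac{C\Gamma}{c\log(r_0/\ve)}\,E(\B_{r_x}(x)).
\]
Vitali's lemma gives disjoint balls $\B_{r_x}(x)$ whose five-fold dilates cover $Z'$. Hence the integral of $V$ over the $\ve$-neighbourhood of $Z'$ is at most $C\Gamma E(Z^+)/(c\log(r_0/\ve))$.

Finally, choose a maximal disjoint family of balls $\B_\ve(x)$ with $x\in Z'$. Their doubles cover $Z'$. By \eqref{clear} the family is finite, and the doubles have total radius at most
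\[
\frac{C\Gamma}{c^2\log(r_0/\ve)}\,E(Z^+).
\]
This is at most $\frac\delta2E(Z^+)$ when $\lambda$ is large in terms of $\delta$.
\end{proof}

\end{document}
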